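\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Essential normality of algebraic quotient modules over the polydisc: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
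We characterize the polynomial ideals $I$ for which the quotient module $[I]^\perp$ of $H^2(\D^d)$ is essentially normal, for every $d$ and with no assumption on $I$. When the zero variety is distinguished, the singular values of the commutators are $O(1/n)$. In general no fixed Schatten class suffices. As a step in the proof, we establish the Douglas--Paulsen conjecture on closed polynomial ideals in $H^2(\D^d)$.
\end{abstract}

\noindent{\bf 2020 MSC}. 47A13, 46H25, 32A35

\medskip
\noindent{\bf Key Words}. Essential normality, Hardy space over the polydisc, quotient module, distinguished variety, contracted ideal

\section{Introduction}

Let $\D^d$, $d\ge2$, be the unit polydisc. We regard the Hardy space $H^2(\D^d)$ as a Hilbert module \cite{DP} over $\C[z]=\C[z_1,\ldots,z_d]$. An ideal $I\subset\C[z]$ determines a submodule, its closure $[I]$, and a quotient module $\cN=[I]^\perp$. The coordinates act on $\cN$ by
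$$S_j=PM_{z_j}|_{\cN},$$
where $P$ is the projection onto $\cN$. The module $\cN$ is \emph{essentially normal} if all the commutators $[S_i^*,S_j]$ are compact. This paper determines when that happens. We write $Z(I)$ for the zero set of $I$ in $\C^d$, and put $V=Z(I)\cap\D^d$ and $\partial V=\overline V\cap\partial\D^d$. Following \cite{AM}, $V$ is called \emph{distinguished} if $\partial V\subset\T^d$.

The question comes from Arveson's conjecture on the unit ball \cite{Ar}. That conjecture was recently proved by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}, and it was extended to all polynomial submodules in \cite{DFT2}. On the ball every algebraic quotient is essentially normal, and the commutators lie in the Schatten class $\mathcal L^p$ once $p$ exceeds the dimension of the variety.

On the polydisc the answer depends on the ideal, as Douglas and Misra \cite{DM} observed. Clark \cite{Cla} treated ideals defined by Blaschke products, and Guo and Wang \cite{GW} settled the homogeneous case for $d=2$. For arbitrary $d$, Wang and Zhao \cite{WZ1} proved that a homogeneous ideal with distinguished variety has a $(1,\infty)$-essentially normal quotient. In \cite{WZ2} they gave a complete criterion for homogeneous ideals. They also suggested there that essential normality should force $\dim V\le1$ without homogeneity.

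The work closest to ours is that of Guo, Wang and Zhu \cite{GWZ}. For $d=2$ they characterize essential normality for all ideals, and in the distinguished case they show that the singular values satisfy $s_n([S_i^*,S_j])=O(1/n)$. For $d\ge3$, the introduction of \cite{GWZ} records the solution of the quasi-homogeneous case. It also records a theorem of Guo and Zhao, which gives essential normality for radical distinguished ideals whose zeros are regular along the boundary.

Our criterion applies to every ideal in every dimension. To state it, let
$$\varphi_\lambda(z)=\Big(\frac{\lambda_i-z_i}{1-\bar\lambda_iz_i}\Big)_{i=1}^d,\qquad B(\lambda,r)=\varphi_\lambda(r\D^d),\qquad \Lambda(\zeta)=\{i:|\zeta_i|=1\}.$$
For an ideal $J$, let $J^{\inn}$ be the intersection of those primary components of $J$ that have a zero in $\D^d$. If there are none, $J^{\inn}=\C[z]$. Let $\cP_k$ be the space of polynomials of degree at most $k$ in each variable, and set
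$$I_k(\lambda)=\Big\{\prod_i(1-\bar\lambda_iz_i)^k\cdot p\circ\varphi_\lambda:\ p\in I\cap\cP_k\Big\}\subset\cP_k .$$
Suppose that for every $k$ the subspaces $I_k(\lambda_n)$ converge to a subspace $J_k$. Then $J=\bigcup_kJ_k$ is called the \emph{limit ideal} of $I$ along $(\lambda_n)$. Every sequence has a subsequence along which the limit ideal exists.

\begin{thm}\label{main}
For an arbitrary ideal $I\subset\C[z]$ the following are equivalent.
\begin{itemize}
\item[(a)] $[I]^\perp$ is essentially normal.
\item[(b)] For every $j$ and every $0<r<1$,
$$\inf_{p\in I}\ \sup_{z\in B(\lambda,r)}|z_j-\lambda_j-p(z)|\longrightarrow0\qquad\text{as }\lambda\in V\text{ tends to }\partial\D^d.$$
\item[(c)] If $J$ is the limit ideal of $I$ along a sequence in $V$ converging to $\zeta\in\partial\D^d$, then $z_j\in J^{\inn}$ for all $j\notin\Lambda(\zeta)$.
\end{itemize}
These conditions imply $\dim V\le1$.
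\end{thm}

Thus the coordinates must be asymptotically constant modulo $I$ on hyperbolic balls. At all but finitely many points of $\partial V$, this amounts to a count of zeros in one boundary fibre (Theorem \ref{fibre}). For $d=2$ and for homogeneous ideals there are no exceptional points, and one obtains the criteria of \cite{GWZ,WZ2}. For $d\ge3$ the exceptional points can decide the answer.

If $V$ is distinguished, then (b) holds with $p=0$. In this case we prove more. The next theorem removes homogeneity from the main theorem of \cite{WZ1}, and removes the restriction $d=2$ from \cite[Theorem 1.5]{GWZ}.

\begin{thm}\label{dist}
Let $I\subset\C[z]$ be any ideal with $\partial V\subset\T^d$. Then for all $i,j$,
$$s_n(1-S_i^*S_i)+s_n(1-S_iS_i^*)+s_n([S_i^*,S_j])=O(1/n).$$
In particular $[I]^\perp$ is $(1,\infty)$-essentially normal. The rate is optimal for every $d$.
\end{thm}

Without the distinguished hypothesis, the commutators need not be Hilbert--Schmidt \cite{GKZ}. In contrast with the ball, there is no bound at all in terms of the dimension.

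\begin{thm}\label{schatten}
For every $p<\infty$ there is a radical ideal $I\subset\C[z_1,\ldots,z_5]$ with $\dim V=1$ such that $[I]^\perp$ is essentially normal and $[S_5^*,S_5]\notin\mathcal L^p$.
\end{thm}

The key step toward Theorem \ref{main} is to discard the components of $I$, and of its limit ideals, that touch the polydisc only from outside. Douglas and Paulsen conjectured that $[I]\cap\C[z]=I$ exactly when every algebraic component of $I$ meets $\D^d$. Sufficiency is proved in \cite{DPSY}, and Gelca \cite{Ge} proved the conjecture for $d=2$. We know of no earlier proof for $d\ge3$.

\begin{thm}\label{DP}
For every ideal $I\subset\C[z]$ we have $[I]\cap\C[z]=I^{\inn}$. In particular, an ideal without zeros in $\D^d$ is dense in $H^2(\D^d)$.
\end{thm}

\begin{rem}
Limits of rescaled ideals, and the passage of ideal membership to such limits, are used on the ball in \cite{BD} and \cite[Section 3]{DFT2}. Lemma \ref{closure} below is a statement of the same kind. The implication (a)$\Rightarrow$(b) is the reproducing kernel test of \cite{WZ2}. Lemma \ref{square} is modelled on the vaguelette estimates of wavelet theory \cite{MC}, and Section 2 is in the spirit of peak set constructions such as \cite{DO}.
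\end{rem}

Section 2 contains the proof of Theorem \ref{DP}, and Section 3 treats distinguished varieties. Theorem \ref{main} is proved in Section 4. Section 5 discusses boundary fibres and proves Theorem \ref{schatten}.

\section{Ideals without zeros in the polydisc}

In this section $d=1$ is allowed. Let $\cO_x$ be the ring of holomorphic germs at $x$. Recall from \cite{Se} that $\cO_x$ is faithfully flat over the localization of $\C[z]$ at $x$, and that a radical ideal generates the ideal of all germs vanishing on its zero set. The first fact gives
\begin{equation}\label{in}
J^{\inn}=\{p\in\C[z]:\ p\in J\cO_x\text{ for all }x\in\D^d\}.
\end{equation}

We shall need density in a norm slightly stronger than that of $H^2$. Let $\cD$ be the space of power series $f=\sum f_\alpha z^\alpha$ with
$$\|f\|_{\cD}^2=\sum_\alpha w_\alpha|f_\alpha|^2<\infty,\qquad w_\alpha=\prod_i\log^3(e+\alpha_i).$$
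We have $w_{\alpha+\beta}\le w_\alpha w_\beta$. Hence a function holomorphic near $\overline\D^d$ multiplies $\cD$, and its Taylor series converges in multiplier norm. Comparing coefficients, for $0<\varepsilon<1/2$ and $f$ holomorphic on $\Omega_\varepsilon=(1+\varepsilon)\D^d$ we get
\begin{equation}\label{norms}
\|f\|_{\cD}\le C\log^{3d/2}(1/\varepsilon)\,\|f((1+\varepsilon)\,\cdot)\|_{H^2},\qquad \|f\|_{\cD}\le C\varepsilon^{-d}\|f\|_{L^2(\Omega_\varepsilon)}.
\end{equation}

Call $E\subset\overline\D^d$ \emph{thin} if there is $c>0$ such that, for all small $\eta>0$, some polynomial $h$ satisfies
\begin{gather*}
\re h\ge0\ \text{ on }\overline\D^d,\qquad 0\le h(0)\le\eta^c,\\
\re h(z)\ge1\ \text{ whenever }z\in\overline\D^d\text{ and }\dist(z,E)\le\eta .
\end{gather*}
A finite union of thin sets is thin.

\begin{lem}\label{fejer}
For each $l\ge1$ there are constants $R_0$ and $C$ with the following property. Let $R\ge R_0$ be an integer and let $E\subset\T^l$. Suppose that for each $y\in E$ there is $n\in[1,R^{1/4}]^l$ with
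\begin{equation}\label{flat}
\Big|\sum_in_i\im(y'_i\bar y_i)\Big|\le R^{1/4}|y'-y|^2\qquad(y'\in E).
\end{equation}
Then there is a polynomial $h$ with $\re h\ge0$ on $\overline\D^l$ and $0\le h(0)\le CR^{-1/2}$, such that $\re h\ge1$ at all points of $\overline\D^l$ within distance $R^{-l-3}$ of $E$.
\end{lem}

\begin{proof}
Let $F_R(x)=|R^{-1}\sum_{k=0}^{R-1}e^{ikx}|^2$. Its Fourier coefficients are nonnegative, have sum $1$, and vanish for $|k|\ge R$. Its mean is $1/R$. Moreover $F_R(x)\ge1/2$ for $|x|\le1/R$, and $F_R(x)\le\min\{1,\pi^2/(Rx)^2\}$ for $|x|\le\pi$.

Use angular coordinates $\theta$ on $\T^l$, with the maximum metric. Choose a maximal subset $Y\subset E$ whose points are more than $1/R$ apart. For $y\in Y$, with angle $\theta^y$ and vector $n$, put
$$\chi_y(\theta)=\prod_iF_R(\theta_i-\theta_i^y),\qquad \nu^y=(\lceil Rn_i\rceil)_i .$$
The decay of $F_R$ gives $\sum_y\chi_y\le C_0$, where $C_0$ depends only on $l$. With $T=\lfloor R^{1/2}\rfloor$, define
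$$u=\frac{C_0}{T}+\sum_{y\in Y}\chi_y\Big(F_T\big(\nu^y\cdot(\theta-\theta^y)\big)-\frac1T\Big).$$
Then $u\ge\sum_y\chi_yF_T(\nu^y\cdot(\theta-\theta^y))\ge0$.

The frequencies of the $y$-th summand have the form $t\nu^y+k$, with $0<|t|<T$ and $|k_i|<R\le\nu_i^y$. All coordinates of such a vector have the sign of $t$. Hence $u=\re h_0$ on $\T^l$ for a polynomial $h_0$ with $h_0(0)=C_0/T$, and $\re h_0\ge0$ on $\overline\D^l$.

A point $\theta\in E$ lies within $1/R$ of some $\theta^y$. By (\ref{flat}), $\nu^y\cdot(\theta-\theta^y)=O(R^{-3/4})$, which is less than $1/T$ in modulus for large $R$. Thus $u\ge2^{-l-1}$ on $E$.

For large $R$, the degree of $h_0$ in each variable is at most $R^2$, and the moduli of its coefficients have sum $O(R^l)$. So its Lipschitz constant on $\overline\D^l$ is $O(R^{l+2})$. Now take $h=2^{l+2}h_0$.
\end{proof}

We use the following facts about semialgebraic sets \cite{BCR}. Such a set is a finite disjoint union of Nash (real-analytic semialgebraic) submanifolds, on which a given semialgebraic map may be taken to be analytic. Semialgebraic surjections have semialgebraic sections. If $A\neq\emptyset$, then $\dim(\overline A\setminus A)<\dim A$. A semialgebraic function of $\delta>0$ is bounded near $0$ by a power of $1/\delta$.

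For $L\subset\{1,\ldots,d\}$, let $\pi_L$ be the projection onto the coordinates in $L$.

\begin{lem}\label{thin}
If $Z(J)\cap\D^d=\emptyset$, then $K=Z(J)\cap\overline\D^d$ is thin.
\end{lem}

\begin{proof}
We show by induction on the dimension that every semialgebraic set $A\subset K$ is thin. The empty set is thin.

Partition $A$ into Nash submanifolds $\Sigma$ on each of which $\Lambda(x)=\Lambda\ne\emptyset$ is constant. For $v\in T_x\Sigma$ and $i\in\Lambda$, put $\theta_i(v)=\im(v_i\bar x_i)$.

These numbers cannot all be positive. If they were, take an analytic arc $\gamma$ in $\Sigma$ with $\gamma(0)=x$ and $\gamma'(0)=v$. Its holomorphic extension stays in $Z(J)$, and
$$\gamma_i(\sqrt{-1}\,\tau)=x_i(1-\tau\theta_i(v))+O(\tau^2)\qquad(i\in\Lambda).$$
So the extension enters $\D^d$, a contradiction. By the separation theorem, there is therefore a nonzero $n\in[0,\infty)^\Lambda$ with $\sum n_i\theta_i(v)=0$ for all $v\in T_x\Sigma$.

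Let $\Sigma_L$ be the set of $x$ for which $n$ can be chosen with support exactly $L$. These semialgebraic sets cover $\Sigma$. Choose a semialgebraic section $\sigma:\pi_L(\Sigma_L)\to\Sigma_L$ of $\pi_L$. Choose also a semialgebraic map $n:\pi_L(\Sigma_L)\to[1,\infty)^L$ such that $n(y)$ is such a vector at $\sigma(y)$. Partition $\pi_L(\Sigma_L)$ into Nash submanifolds $N\subset\T^L$ on which $\sigma$ and $n$ are analytic. Differentiating $\pi_L\circ\sigma=\mathrm{id}$ gives
\begin{equation}\label{conormal}
\sum_{i\in L}n_i(y)\im(v_i\bar y_i)=0\qquad(y\in N,\ v\in T_yN).
\end{equation}
Thus $A$ is a finite union of Nash submanifolds $A'$, each mapped by some $\pi_L$ into such an $N$. It suffices to treat one $A'$.

The compact set $B=\overline{A'}\setminus A'\subset K$ is thin by the induction hypothesis. For $\delta>0$ let
$$E_\delta=\pi_L\{x\in\overline{A'}:\dist(x,B)\ge\delta\},$$
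with $\dist(x,\emptyset)=\infty$. This is a compact subset of $N$. By (\ref{conormal}) and Taylor's formula, there is $M\ge1$ such that
$$n(y)\in[1,M]^L,\qquad \Big|\sum_{i\in L} n_i(y)\im(y_i'\bar y_i)\Big|\le M|y'-y|^2\qquad(y,y'\in E_\delta).$$
The least such $M$ is a semialgebraic function of $\delta$. So $M\le\delta^{-b}$ for small $\delta$, with some $b\ge1$.

Given a small $\eta$, put $R=\lfloor\eta^{-1/(d+3)}\rfloor$ and $\delta=R^{-1/(4b)}$. Then Lemma \ref{fejer} applies to $E_\delta$. If $\dist(z,A')\le\eta$, then either $\pi_Lz$ is within $R^{-|L|-3}$ of $E_\delta$, or $z$ is within $2\delta$ of $B$. Add the polynomial of Lemma \ref{fejer}, taken in the variables $\pi_Lz$, to the polynomial for $B$ at scale $2\delta$. The value of the sum at $0$ is bounded by a fixed positive power of $\eta$. Hence $A'$ is thin.
\end{proof}

\begin{prop}\label{dense}
An ideal $J$ without zeros in $\D^d$ is dense in $\cD$.
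\end{prop}

\begin{proof}
Polynomials are multipliers, so a product of dense ideals is dense. Since $J$ contains a power of $\sqrt J$, we may assume that $J$ is radical. Let $p=(p_1,\ldots,p_s)$ generate $J$, and let $K$ be as in Lemma \ref{thin}.

By the \L ojasiewicz inequality \cite{BCR}, there is $\gamma>0$ such that, for small $\varepsilon$,
$$z\in\Omega_\varepsilon,\quad |p(z)|\le2\varepsilon\quad\Longrightarrow\quad\dist\big(z/(1+\varepsilon),K\big)\le\eta:=\varepsilon^\gamma .$$
Take $c$ and $h$ from the thinness of $K$, and set
$$f(z)=\exp\big(-\eta^{-c/2}h(z/(1+\varepsilon))\big).$$
Then $|f|\le1$ on $\Omega_\varepsilon$ and $f(0)\ge1-\eta^{c/2}$. Hence $\|1-f((1+\varepsilon)\,\cdot)\|_{H^2}^2\le2\eta^{c/2}$. By (\ref{norms}), $f\to1$ in $\cD$ as $\varepsilon\to0$. On the other hand, $|f|\le\exp(-\eta^{-c/2})$ on $\Omega_\varepsilon\cap\{|p|\le2\varepsilon\}$.

Let $0\le\chi\le1$ be smooth, with $\chi=1$ where $|p|\le\varepsilon$, $\chi=0$ where $|p|\ge2\varepsilon$, and $|\bar\partial\chi|\le C/\varepsilon$ on $\Omega_\varepsilon$. Apply H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} with the plurisubharmonic weight $2d\log|p|$. It gives $v$ with $\bar\partial v=f\bar\partial\chi$ on $\Omega_\varepsilon$ and
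$$\int_{\Omega_\varepsilon}|v|^2|p|^{-2d}\le C\int_{\Omega_\varepsilon}|f\bar\partial\chi|^2|p|^{-2d}\le C\varepsilon^{-2d-2}\exp(-2\eta^{-c/2}).$$
The function $g=\chi f-v$ is holomorphic, and its $L^2(\Omega_\varepsilon)$ norm is smaller than every power of $\varepsilon$. By (\ref{norms}), $g\to0$ in $\cD$.

Near $Z(J)$ we have $f-g=v$, and $|p|^{-2d}$ is not integrable near any zero of $p$. So $f-g$ vanishes on $Z(J)\cap\Omega_\varepsilon$. Since $J$ is radical, Cartan's Theorem B gives $f-g=\sum p_kg_k$ with $g_k$ holomorphic on $\Omega_\varepsilon$. Hence $f-g$ lies in the closure of $J$ in $\cD$, and so does its limit $1$.
\end{proof}

\begin{cor}\label{synth}
For every ideal $J$, the ideals $J$ and $J^{\inn}$ have the same closure in $\cD$, and hence in $H^2(\D^d)$.
\end{cor}

\begin{proof}
Let $J'$ be the intersection of the remaining primary components. Then $J^{\inn}J'\subset J\subset J^{\inn}$, and $J'$ is dense by Proposition \ref{dense}.
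\end{proof}

\begin{proof}[Proof of Theorem \ref{DP}]
Corollary \ref{synth} gives $I^{\inn}\subset[I]$. Conversely, the ideals $I\cO_x$ are closed under locally uniform convergence \cite[II.D]{GR}. So $[I]\cap\C[z]\subset I^{\inn}$ by (\ref{in}).
\end{proof}

\section{Quotient modules over distinguished varieties}

Replacing $I$ by $I^{\inn}$ changes neither $V$ nor $[I]$. In this section we therefore assume that $I=I^{\inn}$ and that $I$ is proper. Let $\cA$ be the ring of quotients $p/q$ of polynomials with $q$ zero-free on $\overline\D^d$. Note that $I\cA\subset[I]$.

The first lemma will also be used in Section 4.

\begin{lem}\label{fred}
If $\dim V\le1$, then $S_j-\mu$ is Fredholm for almost every $\mu\in\C$.
\end{lem}

\begin{proof}
We may take $j=1$ and $|\mu|<1$. Fix $k\ne1$. Each component of $Z(I)$ projects into an irreducible curve in the $(z_1,z_k)$-plane that meets $\D^2$. A power of the product of the equations of these curves is a polynomial $q_k(z_1,z_k)\in I$, and it has no factor $z_k-c$ with $|c|=1$. Hence the set of $\mu$ for which $q_k(\mu,\cdot)$ has a zero on $\T$ is semialgebraic of dimension at most one. Exclude these $\mu$. Exclude also the finitely many $\mu$ for which $z_1-\mu$ lies in an associated prime of $I$.

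Let $H'\subset H^2(\D^d)$ and $\cA'\subset\cA$ consist of the functions independent of $z_1$. Let $\rho:H^2(\D^d)\to H'$ be restriction to $z_1=\mu$. Each $q_k(\mu,z_k)$ is a unit of $\cA'$ times a polynomial in $z_k$ with all its zeros in $\D$. Successive division by these polynomials gives
$$g=\sum_{k\ge2}q_k(\mu,z_k)\,T_kg+\Pi g\qquad(g\in H'),$$
where $T_k$ and $\Pi$ are bounded on $H'$, preserve $\cA'$, and $\Pi$ has finite rank. Put $Lg=\sum q_kT_kg$. Then
$$L(H')\subset[I],\qquad L(\cA')\subset I\cA,\qquad \rho L=1-\Pi .$$
For $f\in H^2(\D^d)$, the function $f-L\rho f-\Pi\rho f$ lies in $\ker\rho=(z_1-\mu)H^2(\D^d)$. Hence the range of $S_1-\mu$ has finite codimension.

It remains to show that $S_1-\mu$ is injective. The finite-dimensional space $\Pi\rho(I\cA)$ is contained in $\rho(I\cA)$. Choose a linear map $\ell$ from it to $I\cA$ with $\rho\ell=\mathrm{id}$. Suppose that $f\in\cN$ and $(z_1-\mu)f=\lim G_n$ with $G_n\in I$. Then $\rho G_n\to0$. Therefore
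$$G_n'=G_n-L\rho G_n-\ell\,\Pi\rho G_n\in I\cA\cap\ker\rho$$
also converges to $(z_1-\mu)f$. Since $z_1-\mu$ is not a zero divisor in $\cA/I\cA$, we have $G_n'/(z_1-\mu)\in I\cA$. These functions converge to $f$, so $f\in[I]$ and $f=0$.
\end{proof}

For the rest of the section, suppose that $\partial V\subset\T^d$. Each slice $V\cap\{z_1=a\}$ with $a\in\D$ is then a compact analytic set, hence finite. So $Z(I)$ consists of finitely many curves and finitely many points of $\D^d$.

The next lemma is well known for $d=2$.

\begin{lem}\label{reflect}
Let $X$ be the compact Riemann surface of an irreducible curve $Y\subset Z(I)$. The coordinates are nonconstant on $X$. At each point of $X$, the numbers $|z_1|,\ldots,|z_d|$ are all less than $1$, all equal to $1$, or all greater than $1$.
\end{lem}

\begin{proof}
The open set $U\subset X$ where all $|z_i|<1$ is nonempty and not dense. So $\partial U$ is infinite, and all $|z_i|=1$ on $\partial U$. In particular no $z_i$ is constant.

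The curve $Y$ and its reflection under $z\mapsto(1/\bar z_i)_i$ have infinitely many common points, so they coincide. The reflection thus lifts to an antiholomorphic involution $\tau$ of $X$, and $\tau U$ is the set where all $|z_i|>1$.

The set $U$ is open and closed in $\{|z_1|<1\}$. So near a point $x\in\partial U$ with $dz_1(x)\neq0$, it equals the half-disc $\{|z_1|<1\}$. By Schwarz reflection, the other half lies in $\tau U$. Consequently the closed $\tau$-invariant set $\overline U\cup\tau\overline U$ has finite boundary. It has nonempty interior, so it equals $X$.
\end{proof}

The following averaging lemma is the main estimate of this section.

\begin{lem}\label{average}
For each $j\ne1$ there is a constant $C$ with the following property. For every $n\ge1$ there is a finite Blaschke product $\Theta_j$ of degree at most $Cn$ such that
$$\|P(\Theta_j(z_j)g)\|\le Cn^{-1/2}\|g\|\qquad(g\in H').$$
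\end{lem}

\begin{proof}
Consider the disjoint union of the Riemann surfaces of the curves in $Z(I)$. Let $\xi_1(w),\ldots,\xi_m(w)$ be the values of $z_1$ at its points with $z_j=w$, listed with multiplicity. Symmetric polynomials in the $\xi_l$ are rational functions of $w$. By Lemma \ref{reflect} they have no poles on $\overline\D$, and all $|\xi_l(w)|=1$ when $|w|=1$. Thus $\beta=\xi_1\cdots\xi_m$ is a finite Blaschke product, and
$$q=\prod_l(z_1-\xi_l(z_j))\in\cA .$$
Let $b(z_j)$ be a finite Blaschke product vanishing at the isolated points of $Z(I)$. By the Nullstellensatz, a power of $bq$ lies in $I\cA$. After repeating each $\xi_l$ and raising $b$ to that power, we may assume $bq\in I\cA$.

Put
$$H=\prod_{l=1}^m\Big(1-\frac1n\sum_{k=1}^n\big(z_1/\xi_l(z_j)\big)^k\Big),\qquad\Theta_j=b\beta^n .$$
The function $\beta^nH$ is a polynomial in $z_1$ and the $\xi_l$. It is symmetric in the $\xi_l$ and divisible by $q$. Hence $\Theta_jH\in I\cA$, and
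$$P(\Theta_jg)=P\big(\Theta_j(1-H)g\big).$$
Fix $z_j\in\T$. As a function of $z_1\in\T$, each average in $H$ is bounded by $1$ and has $L^2$ norm $n^{-1/2}$. So $1-H$ has $L^2$ norm at most $2^mn^{-1/2}$ in $z_1$. Since $g$ does not depend on $z_1$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
Let $E_i=1-M_{z_i}M_{z_i}^*$, so that $E_1$ is the projection onto $H'$. The space $H'$ is the orthogonal sum of
$$F_n=\bigotimes_{j\ge2}\big(H^2(\D)\ominus\Theta_jH^2(\D)\big)$$
and $d-1$ subspaces, each contained in some $\Theta_j(z_j)H'$. By Lemma \ref{average}, the restriction of $P$ to $H'\ominus F_n$ has norm $O(n^{-1/2})$.

The elements of $F_n$ have the form $p/q_n$, where $\deg p\le Cn$ and $q_n$ is a fixed polynomial without zeros on $\overline\D^d$. Such an element is annihilated by $P$ when $p\in I$. Since $\dim Z(I)\le1$, the Hilbert function of $I$ grows at most linearly. Hence $\dim P(F_n)=O(n)$, and so $s_n(PE_1)=O(n^{-1/2})$. As $1-S_1S_1^*=PE_1|_{\cN}$, we get $s_n(1-S_1S_1^*)=O(1/n)$.

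In particular, $S_1-\mu$ is semi-Fredholm for all $\mu\in\D$, with constant index. The index is finite by Lemma \ref{fred}, so $S_1$ is Fredholm. The polar decomposition of $S_1$ now gives $s_n(1-S_1^*S_1)=O(1/n)$. The same estimates hold for every $S_i$.

Finally, put $C_i=(1-P)M_{z_i}|_{\cN}$. Then
$$C_i^*C_i=1-S_i^*S_i,\qquad[S_i^*,S_j]=\delta_{ij}(1-S_iS_i^*)-C_i^*C_j .$$
Thus $s_n(C_i)=O(n^{-1/2})$, and the estimate for the commutators follows. Optimality is shown in the next example.
\end{proof}

\begin{exam}
Let $I=(z_2-z_1^2,\ldots,z_d-z_1^2)$. Give $z_1$ weight $1$ and the other variables weight $2$, and let $e_k$ be the sum of the monomials of weight $k$. The $e_k$ form an orthogonal basis of $\cN$, with
$$S_1^*e_{k+1}=e_k,\qquad \|e_k\|^2=\binom{\lfloor k/2\rfloor+d-1}{d-1}.$$
So $S_1$ is a weighted shift whose squared weights alternate between $1$ and $(l+1)/(l+d)$, $l\ge0$. Hence $[S_1^*,S_1]$ has the eigenvalues $\pm(d-1)/(l+d)$ and is not of trace class. See \cite{XX} for related computations.
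\end{exam}

\section{Essential normality of general quotient modules}

Now let $I$ be arbitrary. We begin with two lemmas on limits of ideals.

\begin{lem}\label{closure}
Let $p^n\to p$ be rows of $s$ polynomials of bounded degree. Assume that every polynomial relation $p\cdot a=0$ is a limit of relations $p^n\cdot a^n=0$ of bounded degree. Let $F_n\to F$ locally uniformly on an open set $U$, and suppose $F_n\in(p^n)\cO_x$ for all $x\in U$. Then $F\in(p)\cO_x$ for all $x\in U$.
\end{lem}

\begin{proof}
Fix $x\in U$. Let $Q$ be a polynomial matrix whose columns generate the relations of $p$. By flatness they also generate the relations over $\cO_x$. By hypothesis there are matrices $Q_n\to Q$ of bounded degree with $p^nQ_n=0$.

We use Cartan's theorem \cite[II.D, Theorem 2]{GR}. For a matrix $A$ holomorphic on $U$, it provides a compact polydisc $\Delta\subset U$ about $x$, in suitable linear coordinates, and a constant $C$ with the following property. If a vector $g$ is holomorphic near $\Delta$ and its germ at $x$ lies in the range of $A$, then $g=Au$ with $u$ holomorphic near $\Delta$ and $\|u\|\le C\|g\|$. Here the norms are suprema over $\Delta$. Apply this to $A=\mathrm{diag}(p,Q)$, and put $\varepsilon_n=\|p-p^n\|+\|Q-Q_n\|$.

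By Theorem B, the equation $F_n=p^nu$ has solutions holomorphic near $\Delta$. Choose a solution $u_n$ whose norm is at most twice the infimum. We have $pu_n=F_n+(p-p^n)u_n$, so
$$pu_n=pu'\quad\text{with}\quad\|u'\|\le C(\|F_n\|+\varepsilon_n\|u_n\|).$$
Next, $u_n-u'=Qv$ with $\|v\|\le C(\|u_n\|+\|u'\|)$. The vector $u_n-Q_nv=u'+(Q-Q_n)v$ is another solution of $F_n=p^nu$. Therefore
$$\tfrac12\|u_n\|\le C'(\|F_n\|+\varepsilon_n\|u_n\|).$$
So $(u_n)$ is bounded, and Montel's theorem gives $F=pu$ near $x$.
\end{proof}

\begin{lem}\label{limit}
Every sequence $(\lambda_n)$ in $\D^d$ has a subsequence along which the limit ideal $J$ exists. Along such a subsequence the following hold.
\begin{itemize}
\item[(i)] Every element of $J$ is a limit in $\cD$ of functions $q_n\circ\varphi_{\lambda_n}$ with $q_n\in I\cA$.
\item[(ii)] If $q_n\in I$ and $q_n\circ\varphi_{\lambda_n}\to F$ uniformly on $r\D^d$, then $F\in J\cO_x$ for all $x\in r\D^d$.
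\item[(iii)] If $x\in Z(J)\cap\D^d$, there are $x_n\to x$ with $\varphi_{\lambda_n}(x_n)\in V$.
\end{itemize}
\end{lem}

\begin{proof}
The map $p\mapsto\prod_i(1-\bar\lambda_iz_i)^k\,p\circ\varphi_\lambda$ is a linear automorphism of $\cP_k$, and these maps respect products. So $\dim I_k(\lambda)$ is independent of $\lambda$. The subsequence exists by compactness of Grassmannians and a diagonal argument. Also $\cP_lJ_k\subset J_{k+l}$, so $J$ is an ideal. Part (i) holds because $I_k(\lambda)\subset(I\cA)\circ\varphi_\lambda$.

The graded ring $\bigoplus_k\cP_k$ is Noetherian and generated in degree one. Hence there is $k$ such that, for all $l\ge0$,
$$\cP_lJ_k=J_{k+l},\qquad\cP_l(I\cap\cP_k)=I\cap\cP_{k+l}.$$
The second identity gives $\cP_lI_k(\lambda)=I_{k+l}(\lambda)$ for every $\lambda$.

Choose bases $p^n$ of $I_k(\lambda_n)$ converging to a basis $p$ of $J_k$. Then $p$ generates $J$, and $p^n$ generates the pull-back of $I$ by $\varphi_{\lambda_n}$ at every point of $\D^d$. The maps $a\mapsto p^n\cdot a$ and $a\mapsto p\cdot a$ on $\cP_l^s$ all have rank $\dim J_{k+l}$, so their kernels converge. Thus Lemma \ref{closure} applies, and it gives (ii).

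If (iii) failed, a subsequence of the $p^n$ would have no zeros in a fixed neighbourhood of $x$. Lemma \ref{closure} with $F_n=1$ would then give $1\in J\cO_x$, which is false.
\end{proof}

Write $K_\lambda(z)=\prod_i(1-\bar\lambda_iz_i)^{-1}$ and $k_\lambda=K_\lambda/\|K_\lambda\|$.

\begin{prop}\label{nec}
In Theorem \ref{main}, (a) implies (b), and (b) is equivalent to (c). Moreover, (b) implies that for each $j$
\begin{equation}\label{delta}
\delta_j(\lambda):=\inf\big\{\|(z_j-a-q)\circ\varphi_\lambda\|_{\cD}:\ |a|\le1,\ q\in I\cA\big\}\longrightarrow0
\end{equation}
as $\lambda$ tends to $\partial\D^d$ through the whole of $\D^d$.
\end{prop}

\begin{proof}
Assume (a). For $\lambda\in V$ we have $k_\lambda\in\cN$ and $S_j^*k_\lambda=\bar\lambda_jk_\lambda$. Hence
\begin{equation}\label{berezin}
\langle[S_j^*,S_j]k_\lambda,k_\lambda\rangle=\|(S_j-\lambda_j)k_\lambda\|^2=\inf_{p\in I}\|(z_j-\lambda_j-p)\circ\varphi_\lambda\|_{H^2}^2 .
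\end{equation}
The second equality holds because $Ik_\lambda$ is dense in $[I]$ and $\|gk_\lambda\|=\|g\circ\varphi_\lambda\|$. As $\lambda\to\partial\D^d$, $k_\lambda\to0$ weakly, so the left side tends to $0$. This gives (b).

Now let $\lambda_n\to\zeta\in\partial\D^d$ be a sequence in $\D^d$ with limit ideal $J$. In one variable,
$$\varphi_t(z)-t=-\frac{(1-|t|^2)z}{1-\bar tz}.$$
It follows that $z_j\circ\varphi_{\lambda_n}$ converges in $\cD$ to a function $u$. If $j\in\Lambda(\zeta)$, then $u$ is the constant $\zeta_j$, since the displayed function has squared $\cD$-norm $O((1-|t|)^{1/2})$. Otherwise $u=\varphi_{\zeta_j}(z_j)$, and $u-u(0)$ is $z_j$ times a unit of $\cA$.

Assume (b), and let $x\in Z(J)\cap\D^d$. Take $x_n$ from Lemma \ref{limit}(iii), and put $\mu_n=\varphi_{\lambda_n}(x_n)\in V$. Then $\mu_n\to\partial\D^d$, and the $j$-th coordinate of $\mu_n$ tends to $u(x)$. For every $r<1$ there is $r'<1$ with $B(\lambda_n,r)\subset B(\mu_n,r')$ for large $n$. So (b) and Lemma \ref{limit}(ii) give
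\begin{equation}\label{const}
u-u(x)\in J\cO_y\qquad\text{for all }y\in\D^d .
\end{equation}
When all $\lambda_n\in V$, we may take $x=0$. Then (\ref{const}) and (\ref{in}) give (c).

For a general sequence, put $a=u(x)$ if $J$ has a zero $x\in\D^d$, and $a=0$ otherwise. In both cases $u-a\in J^{\inn}\cA$. By Corollary \ref{synth}, $u-a$ lies in the closure of $J$ in $\cD$. By Lemma \ref{limit}(i), $\delta_j(\lambda_n)\to0$. Every sequence tending to $\partial\D^d$ has a subsequence of the kind considered, so (\ref{delta}) follows.

Finally assume (c), and let all $\lambda_n\in V$. Then $u-u(0)\in J^{\inn}\cA$. The argument just given yields $q_n\in I\cA$ with $(z_j-\lambda_{n,j}-q_n)\circ\varphi_{\lambda_n}\to0$ in $\cD$. Elements of $I\cA$ are uniform limits on $\overline\D^d$ of elements of $I$, so (b) follows.
\end{proof}

We note a consequence of (b), obtained by evaluating at $z=\mu_n$:
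\begin{equation}\label{osc}
\lambda_n,\mu_n\in V,\quad\lambda_n\to\partial\D^d,\quad\mu_n\in B(\lambda_n,r)\quad\Longrightarrow\quad\lambda_n-\mu_n\to0 .
\end{equation}

\begin{prop}\label{dim}
Condition (b) implies $\dim V\le1$.
\end{prop}

\begin{proof}
Suppose that a component $Y$ of $Z(I)$, of dimension $k\ge2$, meets $\D^d$. Let $Y^\circ$ be the set of smooth points of $Y$ at which every $\pi_L|_Y$ has its maximal rank $\rho_L$. It is a connected manifold, dense in $Y$. The open set $Y^\circ\cap\D^d$ is nonempty, and it is not dense because $Y$ is unbounded. Its boundary separates $Y^\circ$, and so has real dimension $2k-1$.

The torus $\T^L$ is totally real, so it meets a complex manifold of dimension $\rho_L$ in a set of real dimension at most $\rho_L$. Hence $Y^\circ\cap\pi_L^{-1}(\T^L)$ has real dimension at most $2k-\rho_L$. Therefore some boundary point $\zeta\in Y^\circ$ of $Y^\circ\cap\D^d$ satisfies $\rho_\Lambda\le1$, where $\Lambda=\Lambda(\zeta)$.

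By the rank theorem, $Y$ has local coordinates $(s,t)\in\C^{\rho_\Lambda}\times\C^{k-\rho_\Lambda}$ centred at $\zeta$ in which $\pi_\Lambda$ depends only on $s$. Take points $\lambda_n=(s_n,t_n)\to\zeta$ in $Y\cap\D^d$, and put $\mu_n=(s_n,t_0)$ for a small fixed $t_0\ne0$. These two points have the same $\Lambda$-coordinates, and their other coordinates stay in a compact subset of $\D$. This contradicts (\ref{osc}).
\end{proof}

To pass from the pointwise estimate (\ref{delta}) to compactness, we use a square function. Let $\omega$ be the product over the $d$ coordinates of the measure $\pi^{-1}\log(1/|t|^2)\,dA(t)$ on $\D$. For $f\in H^2(\D^d)$ put
$$W_\alpha f(\lambda)=\langle f,K_\lambda^2\varphi_\lambda^\alpha\rangle,\qquad Gf(\lambda)=\Big(\sum_\alpha\frac{|W_\alpha f(\lambda)|^2}{w_\alpha}\Big)^{1/2}.$$

\begin{lem}\label{square}
The map $W_0:H^2(\D^d)\to L^2(\omega)$ is an isometry, and $\|Gf\|_{L^2(\omega)}\le C\|f\|$.
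\end{lem}

\begin{proof}
The operators $W_\alpha$ are tensor products of their one-variable versions, so we may work with $d=1$. There $W_0z^n=(n+1)\lambda^n$, which shows that $W_0$ is an isometry. Since $\sum_k(k+1)^{-1}\log^{-2}(e+k)<\infty$, it suffices to prove
\begin{equation}\label{Wk}
\|W_k\|^2\le C\,\frac{\log(e+k)}{k+1}.
\end{equation}

Let $c_{m,n}(\lambda)$ be the $n$-th Taylor coefficient of $\varphi_\lambda^m$, where $m,n\ge1$. For $0<\rho<1$,
$$\sum_{n\ge1}\rho^{2n}|c_{m,n}(\lambda)|^2=(1-|\lambda|^{2m})-\frac1{2\pi}\int_0^{2\pi}\big(1-|\varphi_{\rho e^{i\theta}}(\lambda)|^{2m}\big)\,d\theta .$$
Integrate against $dA(\lambda)/(\pi(1-|\lambda|^2))$, and substitute $\lambda=\varphi_{\rho e^{i\theta}}(\mu)$ in the last term. The result is
$$\int_0^1\frac{1-t^m}{1-t}\Big(1-\frac{1-\rho^2}{1-\rho^2t}\Big)dt=\sum_{n\ge1}\rho^{2n}\Big(\frac1n-\frac1{n+m}\Big).$$
Comparing coefficients gives
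\begin{equation}\label{exact}
\int_\D|c_{m,n}(\lambda)|^2\frac{dA(\lambda)}{\pi(1-|\lambda|^2)}=\frac m{n(n+m)} .
\end{equation}

Take $m=k+1$. From $(\varphi_\lambda^m)'=-m(1-|\lambda|^2)K_\lambda^2\varphi_\lambda^k$ we get
$$W_kz^{n-1}(\lambda)=-\frac{n\,\overline{c_{m,n}(\lambda)}}{m(1-|\lambda|^2)} .$$
For different $n$ these functions are orthogonal with respect to any radial measure, because $c_{m,n}(e^{i\theta}\lambda)=e^{i(m-n)\theta}c_{m,n}(\lambda)$. So (\ref{exact}) yields
$$\int_\D|W_kf|^2(1-|\lambda|^2)\frac{dA}\pi\le\sup_n\frac n{m(n+m)}\,\|f\|^2=\frac{\|f\|^2}m .$$

Where $|\lambda|^2\ge1/(m+1)$, we have $\log(1/|\lambda|^2)\le2\log(m+1)\,(1-|\lambda|^2)$. The remaining disc has $\omega$-measure $(1+\log(m+1))/(m+1)$, and on it $|W_kf|\le\|K_\lambda^2\|\,\|f\|\le C\|f\|$. This proves (\ref{Wk}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{nec} and \ref{dim}, only (b)$\Rightarrow$(a) remains. Fix $j$, and write $S=S_j$ and $W=W_0|_{\cN}$.

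By (\ref{delta}), there is a Borel function $a:\D^d\to\overline\D$ such that
$$\delta(\lambda):=\inf_{q\in I\cA}\|(z_j-a(\lambda)-q)\circ\varphi_\lambda\|_{\cD}\longrightarrow0\qquad(\lambda\to\partial\D^d).$$
For instance, let $a(\lambda)$ be the first term of a fixed dense sequence in $\overline\D$ for which this infimum is less than $\delta_j(\lambda)+\dist(\lambda,\partial\D^d)$.

Consider the operator $R=WS^*-M_{\bar a}W$ from $\cN$ to $L^2(\omega)$. For $f\in\cN$ and any $q\in I\cA$,
$$Rf(\lambda)=\langle f,(z_j-a(\lambda))K_\lambda^2\rangle=\langle f,(z_j-a(\lambda)-q)K_\lambda^2\rangle=\sum_\alpha\bar e_\alpha W_\alpha f(\lambda),$$
where $\sum e_\alpha z^\alpha=(z_j-a(\lambda)-q)\circ\varphi_\lambda$. The Cauchy--Schwarz inequality gives
$$|Rf(\lambda)|\le\delta(\lambda)\,Gf(\lambda).$$
By Lemma \ref{square}, the part of $R$ outside a large compact subset of $\D^d$ has arbitrarily small norm. The part inside that compact set is Hilbert--Schmidt. Hence $R$ is compact.

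Since $W$ is an isometry, modulo compact operators we have
$$S^*\equiv W^*M_{\bar a}W,\qquad SS^*=(WS^*)^*(WS^*)\equiv W^*M_{|a|^2}W .$$
Therefore
$$SS^*-S^*S\equiv W^*M_{\bar a}(1-WW^*)M_aW\ge0 .$$
So the image of $S^*$ in the Calkin algebra is hyponormal. By Proposition \ref{dim} and Lemma \ref{fred}, its spectrum has area zero.

Putnam's inequality \cite{Pu} states that $\pi\|[T^*,T]\|\le\mathrm{Area}\,\sigma(T)$ for hyponormal $T$. Applied in a faithful representation of the Calkin algebra, it shows that $[S_j^*,S_j]$ is compact. The $S_j$ commute, so Fuglede's theorem in the same representation shows that every $[S_i^*,S_j]$ is compact.
\end{proof}

\begin{rem}
By (\ref{berezin}), $\cN$ is essentially normal if and only if the Berezin transforms of the self-commutators $[S_j^*,S_j]$ tend to zero along $V$.
\end{rem}

\section{Boundary fibres and Schatten classes}

We again assume, without loss of generality, that $I=I^{\inn}$. Let $\zeta\in\partial V$ and $\Lambda=\Lambda(\zeta)$. Substituting $z_i=\zeta_i$ for $i\in\Lambda$ turns $I$ into an ideal $I_\zeta$ in the remaining variables $z'$. Call $\zeta$ \emph{simple} if $\zeta\in\T^d$, or if $I_\zeta$ has exactly one zero in the open polydisc, counted with multiplicity. Equivalently, $z_j-\zeta_j\in I_\zeta^{\inn}$ for all $j\notin\Lambda$.

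\begin{thm}\label{fibre}
\begin{itemize}
\item[(i)] If $\zeta$ is simple, then the limit in (b) holds as $\lambda\to\zeta$. In particular, $\cN$ is essentially normal if every point of $\partial V$ is simple.
\item[(ii)] If $\cN$ is essentially normal, then all but finitely many points of $\partial V$ are simple. Every $\zeta\in\partial V$ with $|\Lambda(\zeta)|=1$ is then simple.
\end{itemize}
\end{thm}

\begin{proof}
(i) As $\lambda\to\zeta$, the $\Lambda$-coordinates on $B(\lambda,r)$ tend uniformly to $\pi_\Lambda\zeta$, while $z'$ stays in a compact subset of the open polydisc. This settles the case $j\in\Lambda$. For $j\notin\Lambda$, Corollary \ref{synth} shows that $z_j-\zeta_j$ is a uniform limit, on that compact set, of polynomials $p(\pi_\Lambda\zeta,z')$ with $p\in I$. The limit in (b) follows.

(ii) Since $\dim V\le1$, a point $\zeta\in\partial V$ is a limit of points $\lambda_n\in Y\cap\D^d$ for some irreducible curve $Y\subset Z(I)$. The map $\pi_\Lambda$ is nonconstant on $Y$. Let $\Gamma$ be the Zariski closure of its image, and consider the $\C[\Gamma]$-module
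$$M=\C[\Gamma][z']\,/\,I\,\C[\Gamma][z'].$$
By generic freeness \cite[Theorem 14.4]{Ei}, $M$ is flat at all but finitely many points of $\Gamma$. There are finitely many pairs $(Y,\Lambda)$, and $\pi_\Lambda$ is finite-to-one on $Y$. So $M$ is flat at $\pi_\Lambda\zeta$ for all but finitely many $\zeta$. If $\Lambda=\{i\}$, it is always flat there, since $\Gamma=\C$ and $z_i-\zeta_i$ lies in no associated prime of $I$.

Suppose that $M$ is flat at $\pi_\Lambda\zeta$, and let $p$ be a row of generators of $I$. Every relation of $p(\pi_\Lambda\zeta,\cdot)$ then lifts to a relation of $p$ over $\C[\Gamma][z']$. Hence Lemma \ref{closure} applies to the rows $p(\pi_\Lambda\lambda_n,\cdot)$. Restricting (b) to the slices $\pi_\Lambda z=\pi_\Lambda\lambda_n$, we obtain $z_j-\zeta_j\in I_\zeta^{\inn}$ for all $j\notin\Lambda$.
\end{proof}

\begin{cor}
Suppose that $d=2$, or that $I$ is quasi-homogeneous with positive integer weights. Then $\cN$ is essentially normal if and only if every point of $\partial V$ is simple.
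\end{cor}

\begin{proof}
For $d=2$, a boundary point either lies on $\T^2$ or has $|\Lambda|=1$. In the quasi-homogeneous case, the weighted circle action preserves the set of non-simple points, and it has no finite orbit in $\partial\D^d$.
\end{proof}

For $d=2$ this is the sub-distinguished condition of \cite{GWZ}. In higher dimensions, finitely many non-simple points can destroy essential normality.

\begin{exam}
Let $I$ be the ideal of the two disjoint lines
$$\lambda(t)=\Big(t,\frac{1+t}2,0\Big),\qquad\mu(t)=\Big(\frac{1+t}2,t,\frac12\Big).$$
Since $|2t-1|>1$ for $t\in\T\setminus\{1\}$, the only non-simple points of $\partial V$ are $\lambda(1)$ and $\mu(1)$. For $0<t<1$ we have $\mu(t)\in B(\lambda(t),2/3)$. So (\ref{osc}) fails, and $\cN$ is not essentially normal.
\end{exam}

A non-simple point can also leave essential normality intact while making the singular values decay slowly.

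\begin{proof}[Proof of Theorem \ref{schatten}]
For $i\le4$ use the coordinates $s_i=(1-z_i)/(1+z_i)$, so that $|z_i|<1$ means $\re s_i>0$. Fix an odd integer $m\ge3$, and put
$$g(t)=\frac t{1+t},\qquad h(t)=-\frac{g(t)^{2m}}{8m}.$$
Then $|h'|\le1/4$ on $\re t\ge0$. Let $I$ be the radical ideal of the two rational curves given in the coordinates $(s_1,s_2,s_3,s_4,z_5)$ by
$$A(t)=(t,\ h-t,\ t+h,\ 2h-t,\ 0),\qquad B(t)=(t+h,\ 2h-t,\ t,\ h-t,\ g).$$
Each of $A(t)$ and $B(t)$ lies in $\D^5$ exactly when $t$ belongs to
$$U=\{t:\ 0<\re t<\re h(t)\}.$$
This set is bounded because $h(\infty)<0$.

\medskip
\emph{Simple points.} Let $t\in\partial U$, and suppose first that $\re h(t)>0$. Then exactly one coordinate of $A(t)$ is unimodular, namely $z_1$ or $z_2$. The corresponding open face contains no point of the curve $B$, since on $B$ the conditions $\re s_3,\re s_4>0$ force $\re s_1,\re s_2>0$. The functions $t$ and $h(t)-t$ are injective on $\re t\ge0$ and have no critical points there. So $A(t)$ is simple. The same argument applies to $B(t)$.

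Suppose next that $\re h(t)=0$, so that $\Lambda=\{1,2,3,4\}$. On each curve, one of $s_1,s_3$ is the parameter. The pair $(s_1+s_2,s_3+s_4)$ equals $(h,3h)$ on $A$ and $(3h,h)$ on $B$. So the two curves have a common value of $(s_1,\ldots,s_4)$ only where $h=0$, that is, at $t=0$. Thus every point of $\partial V$ other than $\zeta=A(0)=B(0)$ is simple.

\medskip
\emph{The point $\zeta$.} Let $\lambda=A(t)$ or $\lambda=B(t)$, with $t\to0$ in $U$. Then $\re s_i(\lambda)=O(|t|^{2m})$. Hence $s_1$ and $s_3$ both equal $t+O(|t|^{2m})$ on $B(\lambda,r)$. For small $t$, the function
$$f=z_5-g(s_3)\,\frac{s_1-s_3+h(s_1)}{h(s_1)+h(s_3)}$$
is therefore holomorphic on $B(\lambda,r)$, and $z_5-\lambda_5-f=O(|t|)$ there. It vanishes on both curves. Since $I$ is radical, Theorem B shows that $f$ is a locally uniform limit of elements of $I$ on $B(\lambda,r)$. As $r$ is arbitrary, (b) holds at $\zeta$ for $j=5$. It is trivial for $j\le4$. By Theorems \ref{fibre}(i) and \ref{main}, $\cN$ is essentially normal.

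\medskip
\emph{The lower bound.} Put
$$y_n=n^{-1/(2m-1)},\qquad t_n=\frac{y_n^{2m}}{16m}+iy_n .$$
Since $m$ is odd, $h(t_n)=(1+o(1))\,y_n^{2m}/(8m)$. So $t_n\in U$ for large $n$, and we consider only such $n$. Let $\lambda_n=A(t_n)$ and $\mu_n=B(t_n)$. The $s$-coordinates of these points have real parts comparable to $y_n^{2m}$ and differ by $\pm h(t_n)$. Their fifth coordinates tend to $0$. Hence $|\langle k_{\lambda_n},k_{\mu_n}\rangle|$ is bounded below, and (\ref{berezin}) gives
$$\langle[S_5^*,S_5]k_{\lambda_n},k_{\lambda_n}\rangle\ge|\langle S_5k_{\lambda_n},k_{\mu_n}\rangle|^2=|g(t_n)|^2\,|\langle k_{\lambda_n},k_{\mu_n}\rangle|^2\ge c\,y_n^2 .$$

Since $\re t_n$ is comparable to $y_n-y_{n+1}$, the measure $\sum(\re t_n)\delta_{t_n}$ is a Carleson measure on the half-plane. So the normalized kernels at the first coordinates of the $\lambda_n$ form a Bessel sequence. Tensoring with unit vectors preserves this property, so $(k_{\lambda_n})$ is a Bessel sequence too. Therefore, for $p\ge1$,
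$$\sum_n|\langle Tk_{\lambda_n},k_{\lambda_n}\rangle|^p\le C\|T\|_{\mathcal L^p}^p .$$
If $[S_5^*,S_5]\in\mathcal L^p$, it follows that $\sum y_n^{2p}<\infty$, that is, $p>m-1/2$. Since $m$ can be arbitrarily large, the theorem follows.
\end{proof}

\begin{rem}
We do not know whether essential normality of $[I]^\perp$ always implies that the commutators lie in $\mathcal L^p$ for some finite $p$ depending on $I$.
\end{rem}

\end{document}
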